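\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbf C}\newcommand{\RR}{\mathbf R}\newcommand{\QQ}{\mathbf Q}\newcommand{\ZZ}{\mathbf Z}
\newcommand{\A}{\mathbf A}\newcommand{\Qb}{\overline{\QQ}}\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Oo}{O}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\tor}{tor}\DeclareMathOperator{\ep}{ep}
\newtheorem{introtheorem}{Theorem}\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{On Period Relations for Orthogonal Shimura Varieties}
\author{Claude}
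\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be the part of the middle cohomology of an orthogonal Shimura variety of signature $(2n-1,2)$ over $\QQ$ cut out by a supercuspidal representation with irreducible parameter. We prove the relations
$$
\frac{L(m,M\otimes\chi)}{L(m+1,M\otimes\chi)}\;\in\;(2\pi i)^{-d}\,\frac{c^{\varepsilon}(M)}{c^{-\varepsilon}(M)}\;\Qb,\qquad \varepsilon=(-1)^m\chi(-1),\quad 2d=\dim M,
$$
which Deligne's Conjecture predicts between consecutive critical values. Here $c^\pm(M)$ are Deligne's determinants of periods of the variety itself. The rank is arbitrary and no non-vanishing hypothesis is made. The proof compares the analytic torsion of the Shimura variety, twisted by complex conjugation, with that of the locally symmetric space of $\GL(2n)$, twisted by the outer automorphism.
\end{abstract}

\tableofcontents

\section*{Introduction}

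By the work of Eichler, Manin and Shimura, the critical values of an elliptic cusp form are governed by two numbers, namely its integrals over cycles on which complex conjugation acts by $+1$ and by $-1$. Two assertions are contained in this. The critical values are related to one another, and the constants in these relations are periods of an algebraic variety. Deligne's Conjecture \cite{De} extends both to all motives.

The first assertion is now well understood in higher degree. Januszewski \cite{J1,J2} approached it through rational structures on Harish-Chandra modules, and it was established by Li, Liu and Sun \cite{LLS} for $\GL(n+1)\times\GL(n)$ and by Jiang, Sun and Tian \cite{JST} for representations of symplectic type. Harder and Raghuram \cite{HR} expressed quotients of consecutive critical values through a \emph{relative period} attached to a cuspidal representation $\sigma$ of $\GL(2n)$.

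All these periods come from locally symmetric spaces which are not algebraic varieties, so the second assertion is a separate problem (cf.\ section 5 of \cite{J1}). It has been solved for many motives built from modular forms, see \cite{Ch}. Over CM fields one may compare both sides with Petersson norms, see \cite{GHL,Fa}. For a motive of odd weight over $\QQ$, however, Petersson norms only determine the product $c^+c^-$, cf.\ \cite{Yo}. The quotient $c^+/c^-$ compares two determinants of integrals over real cycles. This difficulty is already present for Siegel threefolds, where it led Harris to his occult periods \cite{Ha}.

In this paper we determine this quotient for orthogonal Shimura varieties of every odd dimension.

Let $n\ge2$, let $V$ be a quadratic space over $\QQ$ of signature $(2q+1,2p)$ with $p+q=n$ and $p\ge1$, and put $G=\SO(V)$. Let $E$ be the representation of highest weight $\mu=(\mu_1\ge\dots\ge\mu_n\ge0)$. Fix an odd prime $\ell$ at which $G$ is split, and a supercuspidal representation $\sigma_\ell$ of $\GL_{2n}(\QQ_\ell)$ with symplectic parameter. The corresponding packet of $G(\QQ_\ell)$ consists of one supercuspidal representation $\pi_\ell$. Fix a compact open subgroup $K^\ell=\prod_{v\ne\ell,\infty}K_v$ contained in a principal congruence subgroup of odd prime level $r\neq\ell$. We consider
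$$
M\;=\;\Hom_{G(\QQ_\ell)}\Big(\pi_\ell,\;\varinjlim_{K_\ell}H^{p(2q+1)}\big(G(\QQ)\backslash G(\A)/K_\infty^0K^\ell K_\ell;\,E_{\Qb}\big)\Big).
$$
Its Hecke eigenspaces are indexed by cuspidal representations $\sigma$ of $\GL_{2n}(\A)$ of symplectic type, and have dimensions $2\binom np m(\sigma)$ with integers $m(\sigma)\geq 0$.

For $p=1$, the space $M$ is a piece of weight $2n-1$ of the cohomology of a Shimura variety over $\QQ$. Moduli spaces of abelian surfaces and of K3 surfaces with level structure are examples. Its $L$-function, without $\Gamma$-factors, is
\begin{equation}\label{eq:L}
L(s,M\otimes\chi)=\prod_\sigma L\big(s-n+\tfrac12,\sigma\otimes\chi\big)^{m(\sigma)}.
\end{equation}
We take this as the definition; see \cite{Zhu} for the comparison with \'etale cohomology. The critical integers are those with $|m-n|\le\mu_n$. Our first main result is

\begin{introtheorem}\label{A}
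Let $p=1$ and $\dim M=2d$. For every Dirichlet character $\chi$ and every $m\ge n$ such that $m$ and $m+1$ are critical,
$$
\frac{L(m,M\otimes\chi)}{L(m+1,M\otimes\chi)}\;\in\;(2\pi i)^{-d}\,\frac{c^{\varepsilon}(M)}{c^{-\varepsilon}(M)}\;\Qb,\qquad\varepsilon=(-1)^m\chi(-1).
$$
\end{introtheorem}

For $\mu_n\ge2$ it follows that Deligne's formula holds modulo $\Qb^\times$, at all critical points and for all twists, up to one common constant. In particular the conjecture for $M$ over $\QQ$ reduces to the conjecture over any one imaginary quadratic field (Corollary \ref{cor}).

Behind Theorem \ref{A} lies a relation valid in every signature. The two components of $G(\RR)$ give a decomposition $M=M^+\oplus M^-$. Let $\vol M^\pm$ be the volume of a $\Qb$-basis for the $L^2$-metric on harmonic forms. Let $\rho(\sigma)$ be the analogous quotient for the two lines that $\sigma$ contributes to the cohomology of $\GL(2n)$ in bottom degree. Up to inversion and an algebraic factor it is the absolute value of the relative period of \cite{HR}.

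\begin{introtheorem}\label{B}
If $\mu_n\ge2$, then for every $p\geq1$
$$
\frac{\vol M^+}{\vol M^-}\;\in\;\prod_\sigma\rho(\sigma)^{\binom{n-1}{p-1}m(\sigma)}\cdot\Qb^\times.
$$
\end{introtheorem}

Theorem \ref{thm:global} in the text is a version for all $\mu$.

We construct no map between the two locally symmetric spaces. By the Cheeger--M\"uller Theorem, each side of Theorem \ref{B} is determined modulo $\Qb^\times$ by the \emph{non-zero} spectrum of the Laplacian, that is, by Maass forms. Twisted endoscopy matches these spectra, and an archimedean computation shows that they are counted with proportional weights. The torsion of $\GL(2n)$ involves all cuspidal degrees, so we also extend the theorem of Harder and Raghuram to all degrees.

Our results stop short of the full conjecture in three respects. We do not evaluate the common constant, we do not prove Galois equivariance, and we treat $M$ as a whole, since analytic torsion does not separate the $\sigma$ of the same level and weight.

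The idea of comparing regulators by combining functoriality with the Cheeger--M\"uller Theorem is due to Calegari and Venkatesh \cite{CV}, for the Jacquet--Langlands correspondence. Bergeron and Lipnowski \cite{BL} studied twisted torsion for base change. Our archimedean computation follows the pattern of Moscovici and Stanton \cite{MSt}, and the twisted Lefschetz numbers in it were studied by Chenevier and Clozel \cite{CC}. For hyperbolic manifolds with cusps a Cheeger--M\"uller Theorem is due to M\"uller and Rochon \cite{MR}. We need one in higher rank, for cuspidal coefficients only, and prove it in section \ref{sec:cm}. We use Arthur's classification \cite{Ar13} throughout; see \cite{AG} for the status of the results on which it rests.

\section{Notation and setup}

For $a,b\in\CC^\times$ we write $a\sim b$ if $a/b\in\Qb$. Note that $a\sim\bar a$ implies $a\sim|a|$. If $B$ is a $\Qb$-structure on a hermitian space, $\vol B$ is the square root of the Gram determinant of a basis. It is well defined up to $\sim$.

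\subsection{The twisted group}

Let $H=\PGL_{2n}$ and $\theta(g)=\eta\,{}^tg^{-1}\eta^{-1}$, where $\eta$ is antidiagonal with alternating entries $\pm1$. The matrix $\eta$ is skew-symmetric and lies in $\SO(2n)$, and $\theta$ preserves the standard pinning. Elements $\delta=g\theta$ of $H\rtimes\langle\theta\rangle$ are called \emph{odd}. The square $\delta^2=g\theta(g)$ is well defined in $\mathrm{SL}_{2n}$. The \emph{norm} $\mathcal N\delta$ is the semisimple class in $\SO_{2n+1}$ whose eigenvalues are $1$ and those of $\delta^2$.

For diagonal $t$ put $x_i=t_i/t_{2n+1-i}$. The $\theta$-orbits of positive roots of $H$ correspond to the positive roots $\alpha=x_ix_j^{\pm1},\,x_i$ of $\SO_{2n+1}$. On the sum of the root spaces in an orbit,
\begin{equation}\label{eq:roots}
\det(1-t\theta)=1-\alpha(\mathcal N(t\theta)).
\end{equation}
Let $\tilde E$ be the representation of $H$ of highest weight $(\mu_1,\dots,\mu_n,-\mu_n,\dots,-\mu_1)$, with $\theta$ fixing a highest weight vector. The twisted Weyl character formula gives $\tr(\delta|\tilde E)=\tr(\mathcal N\delta|E)$.

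For both $G(\RR)$ and $H(\RR)$ we write $K_\infty$ for a maximal compact subgroup, the standard one in the case of $H$, and $\p$ for the tangent space of the symmetric space. The group $K_\infty$ has two components. Let $\sgn$ be the corresponding character and let $\kappa\in K_\infty\smallsetminus K_\infty^0$. Put $a_i=\mu_i+n-i+\frac12$. We scale the invariant metrics so that, in Kuga's Lemma, the infinitesimal character $(\pm\lambda_i)$ gives the Laplace eigenvalue $\sum a_i^2-\sum\lambda_i^2$ for both $(G,E)$ and $(H,\tilde E)$.

\subsection{Stable characters}\label{sec:stable}

Let $\mathcal R_m$ be the group of stable virtual characters of the split group $\SO_{2m+1}(\RR)$. We view them as functions of the characteristic polynomial of a regular element. The group $\mathcal R_m$ is stable under multiplication by algebraic characters, and has a basis $\Theta_\phi$ indexed by the parameters $\phi:W_\RR\to\mathrm{Sp}_{2m}(\CC)$. We use two facts about $\Theta\in\mathcal R_m$.

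\begin{itemize}
\item On any real form $G'$ of $\SO_{2m+1}$, the function $\Theta$ is the character of a virtual representation $\Theta^{G'}$. Up to a sign depending only on $G'$, $\Theta_\phi^{G'}$ is the sum of the standard modules attached to $\phi$, and it is zero if there are none \cite{Sh}.
\item The function $\Theta\circ\mathcal N$ is the character on $\GL_{2m}(\RR)\theta$ of a virtual representation $\tilde\Theta$. Here $\tilde\Theta_\phi$ is the standard module with parameter $\phi$, with $\theta$ fixing the Whittaker functional. See \cite{Me} and \cite[Theorem 2.2.1]{Ar13}; the transfer factor is trivial by \cite{Wa}.
\end{itemize}
Both correspondences commute with parabolic induction. We write $\langle\Theta\rangle$ for the mean value of $\Theta$ over the compact form. Let $\phi_\mu$ be the discrete parameter with infinitesimal character $(\pm a_i)$. By the first fact,
\begin{equation}\label{eq:emu}
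e_\mu:=\langle\Theta_{\phi_\mu}E\rangle=\pm1,\qquad\langle\Theta_\phi E\rangle=0\quad(\phi\ne\phi_\mu).
\end{equation}

\section{Analytic torsion with cuspidal coefficients}\label{sec:cm}

Let $\mathbf G$ be an isotropic adjoint semisimple group over $\QQ$ with symmetric space $\mathcal D$, and let $\mathbf G\subseteq\mathbf G^+\subseteq\mathrm{Aut}(\mathbf G)$. Let $\Gamma\subseteq\mathbf G^+(\QQ)$ be an arithmetic group acting freely, and put $X=\Gamma\backslash\mathcal D$. In this section $E$ is any algebraic representation of $\mathbf G^+$. Let $\tau$ be a representation of $\Gamma$ with finite image and let $\epsilon:\Gamma\to\{\pm1\}$ be a character. The flat bundles $\mathcal F_+=E\otimes\tau$ and $\mathcal F_-=\mathcal F_+\otimes\epsilon$ are defined over $\Qb$. We give them the usual homogeneous metrics and write $\Delta^\pm_j$ for the Laplacians on $j$-forms. We assume:
\begin{itemize}
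\item[(a)] $\tau^{\Gamma\cap N}=0$ for the unipotent radical $N$ of every proper rational parabolic subgroup.
\item[(b)] Elements with $\epsilon(\gamma)=-1$ move every point of $\mathcal D$ by at least some fixed $c_0>0$.
\end{itemize}
Put
$$
k(t)=\sum_j(-1)^jj\,\big(\tr e^{-t\Delta_j^+}-\tr e^{-t\Delta_j^-}\big),\qquad
\log T=\frac12\frac d{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^\infty\big(k(t)-k(\infty)\big)t^{s-1}dt,
$$
$$
R=\prod_j\left(\frac{\vol H^j(X;\mathcal F_+)}{\vol H^j(X;\mathcal F_-)}\right)^{(-1)^j}.
$$

\begin{theorem}\label{thm:cm}
Under (a) and (b), the heat operators are of trace class, square-integrable harmonic forms represent the cohomology uniquely, $T$ is well defined, and $T\sim R$.
\end{theorem}

We approximate $X$ by closed manifolds. In the proof, $c$ and $C$ denote positive constants depending only on the data above.

\subsection{An exhaustion function}

\begin{lemma}\label{lem:h}
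There is a smooth proper function $h\ge0$ on $X$ with the following properties.
\begin{itemize}
\item[(i)] Its covariant derivatives of positive order are bounded, and $|\nabla h|\ge c$ outside a compact set.
\item[(ii)] The injectivity radius at $x$ is at least $ce^{-Ch(x)}$.
\item[(iii)] If $x=gx_0\in\mathcal D$ and $h(x)$ is large, then some group $\Gamma\cap N$ as in (a) has generators $\gamma_i$ with $g^{-1}\gamma_ig=1+O(e^{-ch(x)})$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $x\in\mathcal D$ defines a norm on the Lie algebra $\mathfrak g$. Let $u$ run through the non-zero vectors of a $\Gamma$-stable lattice in $\mathfrak g_\QQ$. Put $b_u(x)=-\log\|u\|_x$ and $b=\max b_u$. Fix $s>\dim\mathfrak g$ and put $\Phi=\sum e^{sb_u}$. By packing, at most $Ce^{y\dim\mathfrak g}$ vectors satisfy $b_u\ge b-y$. Hence
\begin{equation}\label{eq:pack}
\Phi\asymp e^{sb},\qquad\sum(b-b_u)e^{sb_u}\le C\Phi .
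\end{equation}
Let $h$ be $\log\Phi$ plus a constant. By homogeneity the derivatives of $b_u$ are bounded uniformly in $u$ and $x$, so those of $h$ are bounded.

By reduction theory we may assume $x=\omega\exp(Y)x_0$. Here $\omega$ lies in a compact subset of one of finitely many minimal rational parabolic subgroups, and $Y$ lies in the closed positive chamber of a maximal $\QQ$-split torus. We choose $x_0$ so that the weight spaces are orthogonal. Take a simple root $\alpha$ with $\alpha(Y)\ge c|Y|$, and let $N$ be the radical of the corresponding maximal parabolic subgroup. Conjugation by $(\omega\exp Y)^{-1}$ contracts its Lie algebra by a factor $O(e^{-c|Y|})$. Hence $c|Y|-C\le b\le C|Y|+C$. This proves properness and (iii). It also proves (ii), since in bounded curvature the injectivity radius decays at most exponentially in the distance \cite{CLY}.

Among the weights occurring in $u$ that minimize $\lambda(Y)$, choose $\lambda_0$ minimal for the root order. All weights $\lambda$ of $\omega^{-1}u$ satisfy $\lambda(Y)\ge\lambda_0(Y)$. Its $\lambda_0$-component has norm at least $c$, because that of $u$ lies in a fixed lattice. Thus the derivative $\partial_Y$ along $t\mapsto\omega\exp(tY)x_0$ at $t=1$ satisfies
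$$
\partial_Yb_u\ge\lambda_0(Y)\ge b_u-C .
$$
With \eqref{eq:pack} we get $\partial_Yh\ge s(b-C)\ge c|Y|-C$, which completes (i).
\end{proof}

\subsection{Closed approximations}

Choose a smooth function $\psi$ vanishing on $(-\infty,0]$, with $\psi'>0$ on $(0,\infty)$ and $\psi(1)=1$. For large $L$ put
$$
Z_L=\{(x,y)\in X\times\RR:\ \psi(h(x)-L)+y^2=1\},\qquad Z_\infty=X\times\{\pm1\}.
$$
The closed manifold $Z_L$ is the double of $\{h\le L+1\}$ and contains two isometric copies of $\{h\le L\}$. We pull back $\mathcal F_\pm$ with their metrics. By Lemma \ref{lem:h}(i), the preimage $\tilde Z_L\subseteq\mathcal D\times\RR$ is, in a ball of fixed radius around each of its points, a graph with derivatives bounded independently of $L$. For a form $\omega$ with values in $\mathcal F_\pm$ write $Q(\omega)=\|d\omega\|^2+\|d^*\omega\|^2$, and let $\nabla$ be the unitary connection.

\begin{lemma}\label{lem:conf}
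Uniformly for large $L\le\infty$,
\begin{equation}\label{eq:conf}
\|\nabla\omega\|^2+\int_{Z_L}e^{ch}|\omega|^2\;\le\;C\big(Q(\omega)+\|\omega\|^2\big).
\end{equation}
The spectrum is discrete, and for $\lambda\geq2$ there are at most $\lambda^C$ eigenvalues below $\lambda$. Restriction identifies $H^\bullet(Z_L;\mathcal F_\pm)$ with $H^\bullet(X;\mathcal F_\pm)^2$.
\end{lemma}

\begin{proof}
The bound for $\nabla\omega$ is Weitzenb\"ock's formula. Lift $\omega$ to $\tilde Z_L$, let $z$ be a point with $h(z)$ large, and let $B\subseteq\tilde Z_L$ be the ball around $z$ of radius $\varrho=C e^{-ch(z)}$. The $\gamma_i$ of Lemma \ref{lem:h}(iii) map $\frac12B$ into $B$. They have $\epsilon(\gamma_i)=1$ by (b). In a frame on $B$ with bounded connection form they act by $(1+O(\varrho))\otimes\tau(\gamma_i)$.

Let $\omega_0$ be the mean of $\omega$ over $B$ in this frame. Poincar\'e's inequality bounds $\|\omega-\omega_0\|_B$ by $C\varrho(\|\nabla\omega\|_B+\|\omega\|_B)$. By equivariance the same bound holds for $\|\tau(\gamma_i)\omega_0-\omega_0\|_B$. As $\tau$ has finite image, (a) gives $\max_i|\tau(\gamma_i)\omega_0-\omega_0|\ge c|\omega_0|$. Therefore
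$$
\|\omega\|_B^2\le C\varrho^2\big(\|\nabla\omega\|_B^2+\|\omega\|_B^2\big).
$$
Multiply by $\varrho^{-2-\dim X}$ and integrate over $z$ modulo $\Gamma$. Fubini's Theorem on $\Gamma\backslash(\tilde Z_L\times\tilde Z_L)$ gives \eqref{eq:conf}.

Suppose $Q\le\lambda\|\cdot\|^2$ on a space of forms. By \eqref{eq:conf}, each of them has half its mass in $\{h\le C\log\lambda\}$. By Lemma \ref{lem:h}(ii) and the finiteness of the volume of $X$, this set is covered with bounded overlap by $\lambda^{C''}$ embedded balls of radius $\lambda^{-C'}$. If $\omega$ has mean zero on each ball, then $\|\omega\|^2\le C\lambda^{1-2C'}\|\omega\|^2$. For large $C'$ this forces $\omega=0$, and the eigenvalue bound follows.

The proof of \eqref{eq:conf} applies equally to the closed hypersurface $\{h=L\}\subseteq X$. For large $L$ it therefore carries no harmonic forms and is acyclic. Since $\{h\le L\}$ is a deformation retract of $X$, Mayer--Vietoris gives the last claim.
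\end{proof}

\subsection{Proof of Theorem \ref{thm:cm}}

Let $\beta_L$ be a function of $h$ with uniformly bounded gradient, equal to $1$ for $h\le L-1$ and to $0$ for $h\ge L$. Multiplication by $\beta_L$ carries forms from $Z_L$ to $Z_\infty$ and conversely. If $Q(\omega)\le\lambda$ and $\|\omega\|=1$, then \eqref{eq:conf} gives
$$
\|\omega-\beta_L\omega\|=O_\lambda(e^{-cL}),\qquad Q(\beta_L\omega)\le Q(\omega)+O_\lambda(e^{-cL}).
$$
By the min-max principle, the $i$-th eigenvalue on $Z_L$ converges to the $i$-th eigenvalue on $Z_\infty$. In particular the space of square-integrable harmonic $j$-forms on $X$ has dimension at least $\dim H^j(X;\mathcal F_\pm)$. These forms are cuspidal by (a), so they inject into cohomology \cite[Corollary 5.5]{Bo}. Hence the dimensions agree, and the first non-zero eigenvalue on $Z_L$ is bounded below uniformly.

If $\omega$ is harmonic on $Z_\infty$, the harmonic projection $\omega_L$ of $\beta_L\omega$ on $Z_L$ therefore satisfies $\|\omega_L-\beta_L\omega\|\to0$. Its norm tends to that of $\omega$. So does its cohomology class, which can be read off on a fixed compact set. Thus $R(Z_L)\to R^2$, for fixed bases of the cohomology.

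Let $k_L$ be the function $k$ for $Z_L$. Convergence of eigenvalues and Lemma \ref{lem:conf} give $k_L(t)\to2k(t)$, and $|k_L(t)-k_L(\infty)|\le Ce^{-ct}$ for $t\ge1$. For $t\le1$ write $e^{-t\xi^2}=f_t(\xi)+g_t(\xi)$ with even functions, where $\hat f_t$ is supported in $(-c_0,c_0)$ and $g_t(\xi)=O_A(e^{-c/t}(1+|\xi|)^{-A})$ for every $A$. By finite propagation speed and (b), the operators $f_t(\sqrt{\Delta^\pm})$ have the same trace. Hence $|k_L(t)|\le Ce^{-c/t}$. So $T$ is well defined, and $T(Z_L)\to T^2$ by dominated convergence.

The metric on $\det\mathcal F_\pm$ is flat because $\mathbf G$ is semisimple. By the Cheeger--M\"uller Theorem in the form of \cite{Mu} and \cite[Theorem 0.2]{BZ}, the number $T(Z_L)/R(Z_L)$ is therefore the absolute value of a quotient of Reidemeister torsions of complexes over $\Qb$. It is algebraic. It does not depend on $L$, since the $Z_L$ are diffeomorphic compatibly with the flat bundles and the bases. Letting $L\to\infty$ finishes the proof.\qed

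\section{Comparison of torsions}

\subsection{The archimedean weights}

For a Harish-Chandra module $\pi$ put $C^j=\Hom_{K_\infty^0}(\bigwedge^j\p,\pi)$. For orthogonal groups define
$$
\ep(\pi)=\sum(-1)^j\dim C^j,\qquad\tor(\pi)=\sum(-1)^jj\,\tr(\kappa|C^j).
$$
For $\PGL_{2m}(\RR)\rtimes\langle\theta\rangle$ define
$$
\ep(\pi)=\sum(-1)^j\tr(\theta|C^j),\qquad\tor(\pi)=\sum(-1)^jj\,\tr(\kappa\theta|C^j).
$$
These depend only on the character, respectively the twisted character. The virtual modules $\sum(-1)^j\bigwedge^j\p$ and $\sum(-1)^jj\bigwedge^j\p$ have characters $D_k(1)$ and $D_k'(1)$, where $D_k(t)=\det(1-tk|\p)$.

\begin{lemma}\label{lem:ep}
For $m\ge1$ and $\Theta\in\mathcal R_m$ we have $\ep(\Theta^{G'})=\ep(1^{G'})\langle\Theta\rangle$ and $\ep(\tilde\Theta)=2^m\langle\Theta\rangle$.
\end{lemma}

\begin{proof}
If $\phi$ is not discrete, the modules attached to $\Theta_\phi$ are zero or induced from a proper ($\theta$-stable) parabolic subgroup. By Frobenius reciprocity $\ep$ is computed on the compact part of the Levi subgroup. There $D_k(1)=0$, because $k$ fixes a non-zero vector in the split centre. If $\phi$ is discrete and $\phi\neq\phi_0$, there is no cohomology, by Wigner's Lemma. By \eqref{eq:emu} both functionals are thus multiples of $\langle\cdot\rangle$, and we evaluate at $\Theta=1$. Since $\theta$ acts on $\p$ as $-\mathrm{Ad}(\eta)$, the number $\ep(\tilde1)$ is the total Betti number $2^m$ of $\mathrm{SU}(2m)/\SO(2m)$.
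\end{proof}

For $G'=\SO(2a,2m+1-2a)$, the number $\ep(1^{G'})$ is the Euler characteristic of a Grassmannian of oriented planes. It equals $\binom ma$ times the number of components of $G'(\RR)$.

\begin{proposition}\label{prop:tor}
For every $\Theta\in\mathcal R_n$,
$$
\binom{n-1}{p-1}\tor(\tilde\Theta)\;=\;2^{n-1}\tor(\Theta^G).
$$
\end{proposition}

\begin{proof}
Let $\Theta=\Theta_\phi$ and write $\phi=\nu\oplus\phi'\oplus\nu^\vee$ with $\phi'$ discrete. If $\nu$ is reducible, the split centre of the Levi subgroup provides two independent fixed vectors. Then $D'_k(1)=0$ and both sides vanish. If $\nu$ is zero or irreducible of dimension two, then $\phi\otimes\sgn\cong\phi$. Both characters are then invariant under twisting by $\sgn$, which changes the sign of $\tor$, and again both sides vanish.

It remains to treat a character $\nu$. Let $A(\gamma)=\det(1+\gamma)$, an algebraic character of $\SO_{2n-1}$. The trace of $\kappa$ on $K_\infty^0$-invariants is obtained by averaging against $1-\sgn$ over $K_\infty$, and likewise for $\kappa\theta$. By Frobenius reciprocity we may average over the compact part of the Levi subgroup instead. We write $\mathfrak n$ for the nilradical.

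For $G$ the Levi subgroup is $\GL_1\times G'$ with $G'=\SO(2q,2p-1)$. Its compact part consists of the $k=(a,k')$ with $a=\pm1$, and $\sgn k=a\sgn k'$. We have
$$
D_k'(1)=-\det(1-k'|\p')\det(1-k|\mathfrak n).
$$
If $k'$ is outside the identity component, both of its blocks have the eigenvalue $-1$, and the first determinant vanishes. Otherwise only $a=-1$ contributes, and the second determinant is $A(k')$. By Lemma \ref{lem:ep},
$$
\tor(\Theta^G)=-\frac{\nu(-1)}{\#\pi_0(G'(\RR))}\ep\big((\Theta_{\phi'}A)^{G'}\big)=-\nu(-1)\binom{n-1}{p-1}\langle\Theta_{\phi'}A\rangle .
$$

For $H$ we average over $k=(a,k',b)\in\Oo(1)\times\Oo(2n-2)\times\Oo(1)$. On the two-dimensional split centre $\theta$ has eigenvalues $1$ and $-1$, so
$$
D'_{k\theta}(1)=-2\det(1-k'\theta|\p')\det(1-k\theta|\mathfrak n).
$$
If $\det k'=-1$, then $k'\eta$ has eigenvectors for both $1$ and $-1$. Their symmetric product in $\p'$ is fixed by $k'\theta$, and the first determinant vanishes. So only the set where $\det k'=1$ and $ab=-1$ contributes. It has measure $\frac14$. On it $1-\sgn k=2$, and the second determinant is $A(\mathcal N(k'\theta))$ by \eqref{eq:roots}. Therefore
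$$
\tor(\tilde\Theta)=-\nu(-1)\ep\big(\widetilde{\Theta_{\phi'}A}\big)=-\nu(-1)\,2^{n-1}\langle\Theta_{\phi'}A\rangle .\qedhere
$$
\end{proof}

\subsection{Multiplicities}

Let $\Sigma$ be the set of self-dual cuspidal representations of $H(\A)$ with component $\sigma_\ell$ at $\ell$. They are of symplectic type, as the parameter of $\sigma_\ell$ is irreducible and symplectic \cite[Theorems 1.4.1, 1.4.2]{Ar13}. Write $\Theta_\sigma\in\mathcal R_n$ for the character attached to the parameter of $\sigma_\infty$. The action $\varphi\mapsto\varphi\circ\theta$ on $\sigma$ fixes the Whittaker functional, so it is the product of the local actions with this property.

By \cite{St}, $\pi_\ell$ is compactly induced from a representation $\tau_G$ of a compact open subgroup $K_\ell$. Put
$$
\mathcal A=\Hom_{K^\ell K_\ell}\big(\tau_G,L^2(G(\QQ)\backslash G(\A))\big).
$$
This is a representation of $G(\RR)$ to which only cusp forms contribute.

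A \emph{level datum} consists of a compact open subgroup $J=\prod J_v\subseteq H(\A_f)$, an odd element $\delta$ normalizing $J$ with $\delta^2\in J$, and a representation $\tau$ of $J\cup\delta J$ with finite image, subject to two conditions:
\begin{itemize}
\item $\tau|_{J_\ell}$ is a multiple of a representation which compactly induces $\sigma_\ell$.
\item $J_r\cup\delta_rJ_r$ is the image of a subgroup of $\GL_{2n}(\QQ_r)\rtimes\langle\theta\rangle$ whose even elements have all eigenvalues $\equiv1\bmod r$.
\end{itemize}
The element $\delta$ acts as an involution on $\Hom_J(\tau,\sigma_f)$. We denote its trace by $b(\sigma)\in\ZZ$.

\begin{proposition}\label{prop:mult}
The Hecke eigenspaces of $\mathcal A$ are indexed by $\Sigma$, and the one belonging to $\sigma$ has character $a(\sigma)\Theta_\sigma^G$ with $a(\sigma)\in\ZZ$. There are finitely many level data, with traces $b_i$, and numbers $c_i\in\QQ$, such that
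$$
a(\sigma)=\sum_ic_ib_i(\sigma)\qquad\text{whenever }\Theta^G_\sigma\ne0 .
$$
\end{proposition}

\begin{proof}
For finite $v\ne\ell$ let $f_v$ be the idempotent of $K_v$. Let $f_\ell$ be the multiple of the character of $\tau_G^\vee$ with trace $1$ on $\pi_\ell$. It has trace $0$ on all other irreducible representations. The parameter of $\pi_\ell$ factors through no proper endoscopic group. So by the character identities \cite[Theorem 2.2.1]{Ar13} all proper endoscopic transfers of $f_\ell$ vanish. The stable trace formula \cite{Ar03} then equates the trace of $f$ on cusp forms with the stable discrete distribution of the split form, evaluated at the transfer $f^*$. This holds separately for each system of Hecke eigenvalues.

The stable multiplicity formula \cite[Theorem 4.1.2]{Ar13} expands that distribution over global parameters. The function $f^*_\ell$ kills every parameter whose component at $\ell$ is not $\sigma_\ell$. Thus only the $\sigma\in\Sigma$ remain, each with coefficient $1$. By \cite[Corollary 2.1.2]{Ar13}, $f_v^*$ is also the transfer of a function $\tilde f_v$ on $\GL_{2n}(\QQ_v)\theta$. For almost all $v$ we take the characteristic function of $\GL_{2n}(\ZZ_v)\theta$, by the fundamental lemma. We obtain the first claim with
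$$
a(\sigma)=\prod_{v\ne\ell,\infty}\tr\sigma_v(\tilde f_v)
$$
whenever $\Theta_\sigma^G\ne0$. This number is an integer, because a Langlands quotient occurs in $\Theta^G_\sigma$ with coefficient $\pm1$.

Consider the odd $\delta$ for which $\delta^2$ has integral characteristic polynomial and, if $v=r$, has all eigenvalues $\equiv1\bmod r$. They form an open and closed set, and the stable orbital integrals of $f_v^*$ vanish at the norms of all other elements. So we may assume that $\tilde f_v$ is supported in this set. Each such $\delta$ generates, together with a small open subgroup that it normalizes, a compact open subgroup $J_v\cup\delta J_v$. For $v=r$ this group satisfies the condition above.

Split $\tilde f_v$ into finitely many functions, each supported in one coset $\delta J_v$, and expand in irreducible representations $\tau_v$ of $J_v\cup\delta J_v$. This writes $\tr\sigma_v(\tilde f_v)$ as a finite linear combination, independent of $\sigma_v$, of traces of $\delta$ on spaces $\Hom_{J_v}(\tau_v,\sigma_v)$. Only those $\tau_v$ that are trivial on the centre contribute, so we may pass to $H$.

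At $\ell$, the representation $\sigma_\ell$ is compactly induced from an extended maximal simple type $(J_\ell,\tau_\ell)$, unique up to conjugacy \cite{BK}. Hence some odd $\delta_\ell$ normalizes this pair. Its square intertwines $\tau_\ell$ and so lies in $J_\ell$. We extend $\tau_\ell$ so that $\delta_\ell$ has trace $1$ on $\Hom_{J_\ell}(\tau_\ell,\sigma_\ell)$.

Multiplying out gives $a=\sum c_ib_i$ with $c_i\in\CC$. Since $a$ and the $b_i$ take integer values, we may apply a $\QQ$-linear projection $\CC\to\QQ$ to the $c_i$.
\end{proof}

\subsection{The torsion identity}

Let $S_G=G(\QQ)\backslash G(\A)/K_\infty^0K^\ell K_\ell$, with the flat bundle $E\otimes\tau_G^\vee$ and the involution $\iota=\kappa$. For the $i$-th level datum let $S_i=H(\QQ)\backslash H(\A)/K_\infty^0J$, with the flat bundle $\tilde E\otimes\tau^\vee$. Its involution $\iota$ is given by the odd element with components $\kappa\theta$ at $\infty$ and $\delta$ at the finite places.

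In each case the quotient by $\iota$ is a finite union of spaces $\Gamma\backslash\mathcal D$, and the $\pm1$-eigenspaces of $\iota$ are the forms with values in $\mathcal F_\pm$. For $G$ we have $\epsilon=\sgn$. For $H$, the elements of $\Gamma$ with $\epsilon=-1$ are the odd ones, and they have the form $g\theta$ with $\det g<0$.

\begin{lemma}
The groups $\Gamma$ act freely and satisfy (a) and (b).
\end{lemma}

\begin{proof}
A representation that compactly induces a supercuspidal one has no fixed vectors under its intersection with a unipotent radical, since the Jacquet modules vanish. Strong approximation for $N$ gives (a).

A root of unity congruent to $1$ modulo $r$ equals $1$, so $\ker\epsilon$ is torsion-free. Let $\epsilon(\gamma)=-1$. The characteristic polynomial of $\gamma$ (for $G$), respectively of $\gamma^2$ (for $H$), lies in $\ZZ[X]$, and its roots are $\equiv1\bmod r$. By Kronecker's Theorem this element is either unipotent or has an eigenvalue of absolute value at least $1+c$, with $c>0$ depending only on $n$. The second alternative gives (b), and hence freeness.

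The first alternative is impossible for $G$, since $\sgn\gamma=-1$. For $H$ let $\gamma=g\theta$ and $B=g\eta$. Then $B-{}^tB=-(1+\gamma^2)\,{}^tB$. If $\gamma^2$ were unipotent, this skew-symmetric matrix would have the negative determinant $2^{2n}\det g$.
\end{proof}

Theorem \ref{thm:cm} thus provides numbers $T_G\sim R_G$ and $T_i\sim R_i$.

\begin{theorem}\label{thm:torsion}
We have $\;2^{n-1}\log T_G=\binom{n-1}{p-1}\sum_ic_i\log T_i$.
\end{theorem}

\begin{proof}
In each case $k(t)=\sum(-1)^jj\tr(\iota\,e^{-t\Delta_j})$. The spectrum of $S_i$ consists of cuspidal representations with component $\sigma_\ell$, each occurring once. Those that are not self-dual are interchanged in pairs by $\iota$ and contribute nothing. With $\lambda_\sigma$ the common Laplace eigenvalue, Kuga's Lemma gives
$$
k_G(t)=\sum_{\sigma\in\Sigma}a(\sigma)\tor\big((\Theta_\sigma E)^G\big)e^{-t\lambda_\sigma},\qquad
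k_i(t)=\sum_{\sigma\in\Sigma}b_i(\sigma)\tor\big(\widetilde{\Theta_\sigma E}\big)e^{-t\lambda_\sigma}.
$$
The sums converge absolutely by Theorem \ref{thm:cm}. By Proposition \ref{prop:tor} the terms with $\Theta_\sigma^G=0$ vanish in both. Propositions \ref{prop:tor} and \ref{prop:mult} now give $2^{n-1}k_G=\binom{n-1}{p-1}\sum c_ik_i$.
\end{proof}

\section{Period relations}

\subsection{Relative periods in all degrees}

A cuspidal representation $\sigma$ of $H(\A)$ with the infinitesimal character of $\tilde E$ has archimedean parameter $\phi_\mu$. Under $\kappa$ its cohomology decomposes as
$$
H^j(\mathfrak h,K_\infty^0;\sigma_\infty\otimes\tilde E)=\mathcal H_+^j\oplus\mathcal H_-^j,\qquad\dim\mathcal H^j_\pm=h_j:=\binom{n-1}{j-n^2}.
$$
The space $\mathcal H_\pm^j\otimes\sigma_f$ is a subspace of Betti cohomology defined over $\Qb$. For these facts see \cite{Cl}. Fix a $\Qb$-form of $\sigma_f$. By Schur's Lemma, Betti cohomology induces a $\Qb$-structure $B_\pm^j$ on $\mathcal H^j_\pm$. Using an invariant hermitian form on $\sigma_\infty$, put
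$$
\rho_j(\sigma)=\left(\frac{\vol B^j_+}{\vol B^j_-}\right)^{1/h_j}\quad(n^2\le j<n^2+n),\qquad\rho(\sigma)=\rho_{n^2}(\sigma).
$$
For $j=n^2$ the next result is a case of the main theorem of \cite{HR}, whose method we follow.

\begin{proposition}\label{prop:eis}
Let $\sigma$ be self-dual, let $s\in\frac12+\ZZ$ with $\frac12\le s\le\mu_n-\frac12$, and let $\chi$ be a Dirichlet character with $L(s,\sigma\otimes\chi)\ne0$. Then for every $j$
$$
\pi^n\frac{L(s,\sigma\otimes\chi)}{L(s+1,\sigma\otimes\chi)}\;\sim\;\rho_j(\sigma)^{\varepsilon},\qquad\varepsilon=(-1)^{s+n-1/2}\chi(-1).
$$
\end{proposition}

\begin{proof}
Let $P$ and $P'$ be the standard parabolic subgroups of $\GL_{2n+1}$ of types $(2n,1)$ and $(1,2n)$. Consider the normalized induced representations
$$
I=\sigma|\cdot|^{1/2}\times\chi^{-1}|\cdot|^{1/2-s},\qquad I'=\chi^{-1}|\cdot|^{1/2-s}\times\sigma|\cdot|^{1/2}.
$$
Since $s<a_n$, their infinitesimal character is regular and integral, with $\frac12-s$ as its middle entry. Let $W$ be the algebraic representation with the dual infinitesimal character. The relevant Kostant representatives for $P$ and $P'$ both have length $n$.

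\emph{The boundary.} The unnormalized inducing data and the matching Kostant modules are
$$
\begin{array}{lll}
P:&\sigma|\det|\otimes\chi^{-1}|x|^{1/2-s-n},&\tilde E\det^{-1}\otimes\, x^{s+n-1/2};\\[2pt]
P':&\chi^{-1}|x|^{1/2-s+n}\otimes\sigma,&x^{s-n-1/2}\otimes\tilde E.
\end{array}
$$
Each Levi subgroup meets $\SO(2n+1)$ in a copy of $\Oo(2n)$ on which $x=\det$. Collecting the sign characters, Delorme's Lemma \cite[III.3.3]{BW} gives surjections
$$
H^{j+n}(I_\infty\otimes W)\to\mathcal H^j_{-\varepsilon},\qquad H^{j+n}(I'_\infty\otimes W)\to\mathcal H^j_{\varepsilon}
$$
from $(\mathfrak{sl}_{2n+1},\SO(2n+1))$-cohomology. The spaces $\mathcal H^j_{-\varepsilon}\otimes I_f$ and $\mathcal H^j_\varepsilon\otimes I'_f$ are the corresponding summands in the cohomology of the Borel--Serre faces of $P$ and $P'$. Their Betti structures are induced from $B^j_{-\varepsilon}$ and $B^j_\varepsilon$.

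\emph{Eisenstein classes.} The intertwining operator $\mathcal M:I\to I'$, and with it the Eisenstein series, is holomorphic at our point \cite{MW}. By \cite{Fr,FS} and the classification of isobaric representations, the generalized Hecke eigenspace of $I_f$ in the cohomology of $\GL_{2n+1}$ is computed by the span of the Taylor coefficients of this series. As $P$ is not self-associate, the constant term along $P$ identifies this span with the module induced from the inducing datum tensored with the polynomials on the split centre of the Levi subgroup (modulo the centre of $\GL_{2n+1}$). Its cohomology in degree $j+n$ is $\mathcal H^j_{-\varepsilon}\otimes I_f$. So restriction to the face of $P$ is an isomorphism onto this space.

Composing its inverse with restriction to the face of $P'$, we obtain a map
\begin{equation}\label{eq:eis}
\mathcal H^j_{-\varepsilon}\otimes I_f\to\mathcal H^j_\varepsilon\otimes I_f'
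\end{equation}
which respects the Betti structures. By the formula for the constant term along $P'$, it is induced by $\mathcal M=\mathcal M_\infty\otimes\mathcal M_f$. By the Gindikin--Karpelevich formula and the rationality of non-archimedean intertwining operators, $\mathcal M_f$ is $L(s,\sigma\otimes\chi)/L(s+1,\sigma\otimes\chi)$ times a non-zero operator defined over $\Qb$.

\emph{The archimedean operator.} Embed $\sigma_\infty$ in the principal series with characters $|\cdot|^{a_1},|\cdot|^{-a_1},\dots,|\cdot|^{a_n},|\cdot|^{-a_n}$. Polynomial functions with algebraic coefficients on the compact groups give $\Qb$-forms of $\sigma_\infty$, $I_\infty$ and $I'_\infty$. These induce $\Qb$-structures $A^j_\pm$ on $\mathcal H^j_\pm$, compatible with Delorme's Lemma.

Replace $s$ by $s+t$. Then $\mathcal M_\infty$ is the restriction of a product of $2n$ operators of rank one, with parameters $z=s+t\pm a_i$. On each $\SO(2)$-type such an operator acts by an element of $\Qb(z)$ times
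$$
\sqrt\pi\;\Gamma\big(\tfrac{z+e}2\big)\big/\Gamma\big(\tfrac{z+e+1}2\big),\qquad e\in\{0,1\},\quad(-1)^e=\chi(-1).
$$
At an integer $z$, the leading Laurent coefficient of this function lies in $\QQ^\times$ if $z+e$ is even and in $\pi\QQ^\times$ otherwise. The integers $s+a_i$ and $s-a_i$ have opposite parity. Since $\mathcal M_\infty$ converges at $t=0$, the operator $\pi^{-n}\mathcal M_\infty$ is defined over $\Qb$. It is an isomorphism, because $I_\infty$ is irreducible for $|s|<a_n$ \cite{SV}. The map it induces in \eqref{eq:eis} is therefore surjective, hence bijective, and carries $A^j_{-\varepsilon}$ onto $A^j_\varepsilon$.

\emph{Conclusion.} Let $c$ be the left hand side of the asserted relation, and let $\beta_\pm$ be the determinant of a basis of $B^j_\pm$ with respect to one of $A^j_\pm$. The rationality of \eqref{eq:eis} gives $c^{h_j}\beta_{-\varepsilon}\sim\beta_\varepsilon$. By Schur's Lemma the hermitian form on $\sigma_\infty$ can be scaled to take algebraic values on the $\Qb$-form. Then $\vol B^j_\pm\sim|\beta_\pm|$, and so $|c|\sim\rho_j^\varepsilon$. Replacing $\chi$ by $\bar\chi$ replaces $c$ by $\bar c$ and leaves $\beta_\pm$ unchanged. Hence $c\sim\bar c$, and $c\sim|c|$.
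\end{proof}

\subsection{The global period relation}

Let $\Sigma_\mu\subseteq\Sigma$ consist of the $\sigma$ with parameter $\phi_\mu$, and put $d_0=p(2q+1)$. By Proposition \ref{prop:mult}, only these $\sigma$ contribute to the cohomology of $S_G$, and they do so through discrete series. So this cohomology is $M$, in degree $d_0$. By Lemma \ref{lem:ep} the eigenspace of $\sigma$ has dimension $2\binom npm(\sigma)$, where
\begin{equation}\label{eq:m}
m(\sigma)=(-1)^{d_0}e_\mu\,a(\sigma).
\end{equation}

\begin{theorem}\label{thm:global}
For every $\mu$ and every $p\ge1$,
$$
\left(\frac{\vol M^+}{\vol M^-}\right)^{2^{n-1}}\;\sim\;\prod_{\sigma\in\Sigma_\mu}\prod_j\rho_j(\sigma)^{h_j\binom{n-1}{p-1}m(\sigma)} .
$$
\end{theorem}

\begin{proof}
By definition $R_G=(\vol M^+/\vol M^-)^{(-1)^{d_0}}$. To compute $R_i$, we decompose the cohomology of $S_i$ according to $\sigma$. This decomposition is orthogonal, and it is defined over $\Qb$ by strong multiplicity one. If $\sigma\not\cong\sigma^\vee$, then $\iota$ interchanges their eigenspaces isometrically and rationally, so the pair contributes an algebraic factor.

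Let $\sigma\in\Sigma_\mu$. By Lemma \ref{lem:ep} the Lefschetz number of $\theta$ on $\bigoplus_j(\mathcal H_+^j\oplus\mathcal H_-^j)$ is $2^ne_\mu$, and this space has dimension $2^n$. Hence $\theta$ acts in degree $j$ by the scalar $e=(-1)^je_\mu$. Let $U^\pm$ be the eigenspaces of $\delta$ on $\Hom_J(\tau,\sigma_f)$. The eigenspaces of $\iota$ for $+1$ and $-1$ in degree $j$ are
$$
(B^j_+\otimes U^{e})\oplus(B^j_-\otimes U^{-e})\qquad\text{and}\qquad(B^j_-\otimes U^{e})\oplus(B^j_+\otimes U^{-e}).
$$
The quotient of their volumes is $\sim\rho_j(\sigma)^{h_j\,e\,b_i(\sigma)}$. Consequently
$$
R_i\sim\prod_{\sigma\in\Sigma_\mu}\prod_j\rho_j(\sigma)^{h_je_\mu b_i(\sigma)} .
$$
Since the $c_i$ are rational, Theorems \ref{thm:cm} and \ref{thm:torsion} give $R_G^{2^{n-1}}\sim\prod_iR_i^{\binom{n-1}{p-1}c_i}$. Now insert Proposition \ref{prop:mult} and \eqref{eq:m}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
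If $\mu_n\ge2$, Proposition \ref{prop:eis} applies with $s=\frac32$, which lies in the range of absolute convergence. Hence $\rho_j(\sigma)\sim\rho(\sigma)$ for all $j$. Since $\sum h_j=2^{n-1}$, the claim follows from Theorem \ref{thm:global}.
\end{proof}

\section{Deligne's Conjecture}

\subsection{The motivic periods}

Let $p=1$. Then $S_G$ is the set of complex points of a Shimura variety over $\QQ$, and complex conjugation $F_\infty$ acts by $\kappa$ \cite{MS}. The space $M$ lies in the interior cohomology and is pure of weight $2n-1$. Its Hodge decomposition is given by the types of harmonic forms \cite{HZ}, and so is orthogonal. Deligne's period $c^\pm(M)$ is the determinant of the isomorphism
$$
M^\pm\otimes_{\Qb}\CC\to M_\CC/F^n
$$
with respect to a Betti basis and a de Rham basis. Modulo algebraic factors, his conjecture \cite[2.8 and (5.1.8)]{De} asserts that for critical $m$
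\begin{equation}\label{eq:deligne}
L(m,M\otimes\chi)\;\in\;(2\pi i)^{md}\,c^{(-1)^m\chi(-1)}(M)\;\Qb .
\end{equation}

\begin{lemma}\label{lem:c}
We have $c^+(M)/c^-(M)\sim\vol M^+/\vol M^-$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ act on $M^{a,b}$ by $+1$ if $a<b$ and by $-1$ if $a>b$. This operator is unitary, anticommutes with $F_\infty$, and induces the identity on $M_\CC/F^n$. So $c^+/c^-$ is the determinant of $\mathcal C:M^+_\CC\to M^-_\CC$ in Betti bases, and its absolute value is $\vol M^+/\vol M^-$.

Since $\bar\pi_\ell\cong\pi_\ell^\vee\cong\pi_\ell$, conjugation of coefficients induces an antilinear automorphism of $M$. It preserves $M^\pm$ and anticommutes with $\mathcal C$. Hence $\overline{c^+/c^-}\sim c^+/c^-$, and the claim follows.
\end{proof}

\subsection{Compatibility with Deligne's Conjecture}

\begin{proof}[Proof of Theorem \ref{A}]
Put $s=m-n+\frac12$, so that $\frac12\le s\le\mu_n-\frac12$. The denominator is non-zero by absolute convergence. If the numerator vanishes there is nothing to prove. Otherwise Proposition \ref{prop:eis} applies to every $\sigma$ with $m(\sigma)>0$, with $\varepsilon=(-1)^m\chi(-1)$. Theorem \ref{thm:global} and Lemma \ref{lem:c} give
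$$
\frac{c^\varepsilon(M)}{c^{-\varepsilon}(M)}\;\sim\;\prod_\sigma\left(\pi^n\frac{L(s,\sigma\otimes\chi)}{L(s+1,\sigma\otimes\chi)}\right)^{m(\sigma)} .
$$
By \eqref{eq:L} and $d=n\sum m(\sigma)$, this is the assertion.
\end{proof}

\begin{corollary}\label{cor}
Let $\mu_n\ge2$. There is a constant $C_M\in\CC^\times$ such that for all critical $m$ and all Dirichlet characters $\chi$,
$$
L(m,M\otimes\chi)\;\in\;C_M\,(2\pi i)^{md}\,c^{(-1)^m\chi(-1)}(M)\;\Qb .
$$
Moreover, \eqref{eq:deligne} holds for all $m$ and $\chi$ if and only if Deligne's Conjecture holds modulo $\Qb^\times$ for the base change of $M$ to one imaginary quadratic field at one critical point $m>n$.
\end{corollary}

\begin{proof}
By the period relations for symplectic type \cite[Theorem 1.1]{JST} (see also \cite{J2}), each $\sigma$ has two non-zero periods such that
$$
L(\tfrac12+k,\sigma\otimes\chi)\in(2\pi i)^{nk}\,\Omega_{(-1)^k\chi(-1)}(\sigma)\,\Qb
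$$
at all critical points. Taking the product, we find $\Omega_\pm\in\CC^\times$ with $L(m,M\otimes\chi)\in(2\pi i)^{md}\Omega_{(-1)^m\chi(-1)}\Qb$. Theorem \ref{A} at $m=n+1$ gives $\Omega_+/\Omega_-\sim c^+/c^-$, so we may take $C_M=\Omega_+/c^+(M)$.

For an odd quadratic character $\chi$ and critical $m>n$ we then have
$$
L(m,M)L(m,M\otimes\chi)\sim C_M^2\,(2\pi i)^{2md}c^+(M)c^-(M).
$$
Deligne's Conjecture for the base change is this relation without the factor $C_M^2$. Hence both statements are equivalent to $C_M\in\Qb$.
\end{proof}

\end{document}
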